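\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Resurgence of irregular conformal blocks]{Resurgence and Stokes
automorphisms of irregular conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Stokes phenomenon of irregular conformal blocks of the
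Virasoro algebra. The expansions of these blocks at irregular singular
points are formal series, and for general momenta no finite integral
representation is available to study them. We prove that they are
resurgent, for any number of irregular points of integer ranks on the
sphere, any complex central charge and any momenta. Their Stokes
automorphisms are products of quantum dilogarithms of explicit shift
operators attached to saddle connections. The proof recovers a general
block by interpolation from the integrals with two kinds of screening
charges.

As an application, we compute the large order behavior of the blocks
associated with the fifth and fourth Painlev\'e equations.
\end{abstract}
\maketitle

\section{Introduction}

A conformal block of the Virasoro algebra is called irregular if the
energy-momentum tensor has a pole of order greater than two
\cite{Gaiotto}, \cite{GT}. At such a point the block has an expansion
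\begin{equation}\label{eq_intro}
\lambda^{\kappa}\ee^{\kappa'\lambda}Z(\lambda;\nu),\qquad
Z(\lambda;\nu)=1+\sum_{k\ge1}Z_k(\nu)\lambda^{-k},
\end{equation}
where $\lambda$ is a large variable and $\nu$ is a tuple of complex
momenta. We write the central charge as $c=1+6Q^2$ with $Q=b+b^{-1}$.

The algebraic theory of these series is well developed. Nagoya \cite{N15}
defined them through irregular vertex operators and conjectured that at
$c=1$ their Fourier sums are the tau functions of $\mathrm{P_V}$ and
$\mathrm{P_{IV}}$. The conjecture was proved by Nagoya and Nakagawa
\cite{NN}. Irregular vectors of all ranks were constructed in \cite{N26a},
and a combinatorial formula in rank one was given in \cite{N26b}. For
general $c$ the series describe Argyres--Douglas theories \cite{GT} and
quantum Painlev\'e equations \cite{BST}.

Much less is known about their analytic nature. They were expected to
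diverge \cite[Section 3.1]{N15}, as the expansion of Kummer's function at
infinity does, and the basic invariants of a divergent expansion are its
Stokes data. The problem of computing these data was raised by Gaiotto and
Teschner \cite[Section 4.3.2]{GT}. Stokes matrices have been computed for
special blocks that are integrals of small dimension \cite{GH}, \cite{HLR},
\cite{Adachi}. In rank one, Lenells and Roussillon \cite{LR} derived Stokes
kernels as confluent limits of crossing kernels. For the genus expansion of
the refined topological string, Alexandrov, Mari\~no and Pioline
\cite{AMP}, extending \cite{IM}, predicted that the Borel singularities come
in two families, proportional to $b$ and $b^{-1}$, and that the Stokes
automorphisms are quantum dilogarithms. Their derivation assumes resurgence.
To our knowledge, resurgence of \eqref{eq_intro} for general $c$ and $\nu$
has not been proved in the literature, even in rank one.

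We solve this problem for irregular points of integer rank on the sphere.
The singularities are encoded by a rational function $W$. Let $s_i$ be the
values of $W$ at its critical points and at the regular singular points. We
assume that the critical points are simple and that the $s_i$ are distinct.
For all $b\in\C^\times$ and all momenta, we prove that $Z$ is resurgent
(Theorem \ref{thm_res}) and we compute all its Stokes automorphisms (Theorem
\ref{thm_Stokes}). A path from the $i$-th point to the $j$-th point along
which $W$ moves on a straight line contributes, for each $\beta=b^{\pm1}$,
the factor
\begin{equation}\label{eq_E}
E_\beta(Y)=\exp\left(\sum_{k\ge1}
\frac{(-1)^{k-1}Y^k}{2\ii k\sin(\pi k\beta^2)}\right)
\end{equation}
in the direction of $\beta(s_j-s_i)$. Here $Y$ moves the amount $\beta$ from
$\nu_i$ to $\nu_j$, and its coefficient is an explicit product of
exponentials and Gamma functions. Thus the structure predicted in \cite{AMP}
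holds for the expansions at fixed momenta.

Let us explain the method. If every $\nu_i$ lies in $b\Z_{\ge0}$, then $Z$
is the expansion of an integral. These values determine each polynomial
$Z_k(\nu)$, a fact often used in the algebraic theory. They are too sparse
for analytic purposes, because our bound on the Borel transform has order
$3/2$ in $\nu$, which is beyond the range of Carlson's theorem. With both
screening charges of Dotsenko and Fateev \cite{DF}, we have integrals at all
points of $b\Z_{\ge0}+b^{-1}\Z_{\ge0}$. For $b^2\notin\R$ this set is two
dimensional, and it determines entire functions of any order less than two.
We show that a normalized integral with $N$ variables is bounded by
$\exp(CN^2)$. This is exactly what is needed for the Lagrange interpolation
series in $\nu$ to converge far from the origin of the Borel plane.

Several ingredients have known antecedents. The joint use of $b$ and $b^{-1}$
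to determine a function goes back to Teschner's derivation of the Liouville
three-point function \cite{Teschner}. The appearance of $q$-exponentials
when screening contours are moved is familiar from the topological
construction of quantum groups \cite{FW}; see also \cite{TX}. Our
continuation argument is of the Hartogs and Bernstein--Walsh type.

We do not treat half-integer ranks. We also do not prove that the Borel
transform has exponential growth at infinity for general $\nu$. The Stokes
formula is therefore stated to every exponential order, which determines all
singularities in the Borel plane.

The paper has four further sections. Section 2 defines the blocks, compares
them with those of \cite{N15}, and states the theorems. Section 3 treats the
screening integrals. Section 4 passes to general momenta and completes the
proofs. Section 5 contains the application to the Painlev\'e blocks.

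\section{Irregular conformal blocks}

\subsection{Definition}

Let $W(x)$ be a rational function with a pole at $\infty$ such that $W'$ has
only simple zeros. A pole of order $r$ is an irregular singular point of
rank $r$. Let $x_1,\ldots,x_M$ be distinct points, called \emph{centers},
of the following two kinds:
\begin{itemize}
\item all the zeros of $W'$, for which we set $e_i=2$ and $\alpha_i=0$;
\item finitely many other points, not poles of $W$, for which $e_i=1$ and
$\alpha_i\in\C$. They are the regular singular points, with conformal
dimensions $\Delta_i=\alpha_i(Q-\alpha_i)$.
\end{itemize}
We assume that the values $s_i=W(x_i)$ are distinct. The finite poles of $W$
are denoted by $x_{M+1},\ldots,x_{M'}$ and also carry charges
$\alpha_l\in\C$. For $\nu\in\C^M$, put $|\nu|=\max|\nu_i|$, $\nu_l=0$ for
$l>M$, and $a_l=\alpha_l+\nu_l$.

By the \emph{parameters} we mean $b$, the free charges $\alpha_l$, the
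regular singular points, and $W$ with fixed pole orders. The letters $C$ and
$\varepsilon$ denote positive constants, locally uniform in the parameters,
whose values may change from line to line.

Consider particles $t_1,\ldots,t_N$, each having a \emph{type}
$b_k\in\{b,b^{-1}\}$ and attached to a center $x_{i(k)}$. The free field
correlation function of the corresponding screening currents is
\begin{equation}\label{eq_Omega}
\Omega=\prod_{k<l}(t_k-t_l)^{-2b_kb_l}\prod_{k}
\Bigl(\ee^{-\lambda b_kW(t_k)}\prod_{j=1}^{M'}(t_k-x_j)^{-2\alpha_jb_k}\,dt_k\Bigr).
\end{equation}
Near $x_i$, choose a coordinate $x=\varphi_i(u)$ with $W-s_i=u^{e_i}$. For
$l>M$, put $\varphi_l(u)=x_l+u$. Define convergent series without constant
term by
\[
\sum_{m,n}g_{ij}^{mn}u^mv^n=\log\frac{\varphi_i(u)-\varphi_j(v)}{x_i-x_j}
\quad(i\ne j),\qquad
\sum_{m,n}g_{ii}^{mn}u^mv^n=\log\frac{\varphi_i(u)-\varphi_i(v)}{\varphi_i'(0)(u-v)}.
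\]
Let $p_{i,n}=\sum_{i(k)=i}b_ku_k^n$ and $\nu_i=p_{i,0}$. Using $1+b_k^2=Qb_k$,
we find that when all particles are near their centers,
\begin{gather}
\Omega=C_0\,\ee^{-\lambda\sum\nu_is_i}\,\ee^{H}\prod_{i=1}^M\Omega_i,
\label{eq_factor}\\
H=-\sum_{i,j,m,n}g_{ij}^{mn}\,p_{i,m}\,(p_{j,n}+2\alpha_j\delta_{n,0})
+Q\sum_{i,m,n}g_{ii}^{mn}\,p_{i,m+n}.\nonumber
\end{gather}
Here $C_0\neq0$ is a constant, and $\Omega_i$ is the form \eqref{eq_Omega}
of the \emph{local model}, in which $W=u^{e}$, $e=e_i$, and the only charge
is $\alpha=\alpha_i$ at $u=0$. In the local model, integration by parts with
the vector field $\sum_k u_k^{n+1}\partial/\partial u_k$ gives, for
$n\ge1-e$ and $P\in\C[p_1,p_2,\ldots]$,
\begin{equation}\label{eq_loop}
\lambda e\langle p_{n+e}P\rangle=\Bigl\langle\bigl((n+1)Q-2\alpha\bigr)p_nP
-\sum_{m=0}^np_mp_{n-m}P+\sum_{m\ge1}mp_{m+n}\frac{\partial P}{\partial p_m}\Bigr\rangle .
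\end{equation}
For $n=-1$ only the last term is present.

Now let $\nu\in\C^M$ be arbitrary. Put $p_{i,0}=\nu_i$ and regard $p_{i,n}$
($i\le M$, $n\ge1$) as an indeterminate of weight $n/e_i$. At each center,
define $\langle\,\cdot\,\rangle$ by $\langle1\rangle=1$ and by applying
\eqref{eq_loop} to the factor of largest index in a monomial. Take the product
of these functionals over the centers. A monomial of weight $k$ then has
expectation proportional to $\lambda^{-k}$, and zero if $k\notin\Z$.

\begin{dfn}
The normalized irregular conformal block is
$Z(\lambda;\nu)=\langle\ee^H\rangle=\sum_{k\ge0}Z_k(\nu)\lambda^{-k}$.
Its Borel transform is
$\widehat Z(\xi;\nu)=\sum_{k\ge1}Z_k(\nu)\xi^{k-1}/(k-1)!$.
\end{dfn}

This is the free field, or matrix model, construction of irregular blocks
\cite{NS}, \cite{GT}, \cite{NR}, continued polynomially in the numbers of
screening charges. Each $Z_k$ is a polynomial in $\nu$, $\alpha$ and $Q$. The
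series is invariant under each of the substitutions
\begin{equation}\label{eq_sym}
b\mapsto b^{-1},\qquad (b,\alpha,\nu,\lambda)\mapsto(-b,-\alpha,-\nu,-\lambda).
\end{equation}

\begin{lem}\label{lem_Gevrey}
There is $\rho_0>0$ such that $\widehat Z$ converges for $|\xi|\le\rho_0$ and
all $\nu\in\C^M$, and $|\widehat Z(\xi;\nu)|\le C\exp(C|\nu|^{3/2})$ there.
\end{lem}
\begin{proof}
Fix $k\ge1$ and let $|\nu|\le k^{2/3}$. At a center with $e_i=e$, set
\[
v_0=k^{2/3},\qquad v_n=k^{1/3}\quad(1\le n\le e),\qquad v_n=1\quad(n>e).
\]
Let $\|P\|$ be obtained from a polynomial $P$ by replacing the coefficients by
their absolute values and $p_n$ by $k^{n/e}v_n$. We have
\[
(n+1)v_n+\sum_{m=0}^nv_mv_{n-m}\le Ckv_{n+e}\quad(0\le n\le 2k),\qquad
v_{m+n}\le v_mv_{n+e}\quad(m\ge1,\ n\ge1-e).
\]
The indices in a monomial of weight at most $k$ add up to at most $2k$. Hence
one application of \eqref{eq_loop} to such a monomial multiplies the norm by at
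most $C$. It follows that $|\lambda^k\langle P\rangle|\le C^k\|P\|$ for $P$ of
weight $k$.

Every term of $H$ has positive weight, so it contains a product of $v$'s
which is at most $k$. Since $|g_{ij}^{mn}|\le C^{m+n}$, the part of $\ee^H$ of
weight $k$ has norm at most $k^k$ times the coefficient of $\tau^{2k}$ in
$\exp(k\sum_{n\ge1}(C\tau)^n)$. By Cauchy's inequality this coefficient is at
most $C^k$. Thus $|Z_k(\nu)|\le C^k(k-1)!$ for $|\nu|\le k^{2/3}$.

Each term of $H$ has degree at most one in $\nu$, and each use of
\eqref{eq_loop} raises the degree by at most two. So $\deg Z_k\le4k$, and
the homogeneous part of degree $n\geq1$ of $Z_k/(k-1)!$ is bounded by
$C^k(|\nu|/k^{2/3})^n\le C^k|\nu|^n(n/4)^{-2n/3}$. Summing over $n$ and $k$
proves the lemma.
\end{proof}

\subsection{Vertex operators}

Let $V^{[r]}_\Lambda$ be the module induced from a vector with
$L_n|\Lambda\rangle=\Lambda_n|\Lambda\rangle$ for $r\le n\le 2r$ and
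$L_n|\Lambda\rangle=0$ for $n>2r$, where $r\geq 1$ and $\Lambda_{2r}\ne0$. By
\cite[Theorem 2.12]{N15}, for given $\Delta$ and $\beta_r$ there is a unique
operator $\Phi^\Delta(z):V^{[r]}_\Lambda\to V^{[r]}_{\Lambda'}$ such that
\[
[L_n,\Phi^\Delta(z)]=z^n\bigl(z\partial_z+(n+1)\Delta\bigr)\Phi^\Delta(z),\qquad
\Phi^\Delta(z)|\Lambda\rangle=z^{\kappa}\ee^{\sum_{n=1}^r\beta_nz^{-n}}
\bigl(|\Lambda'\rangle+O(z)\bigr).
\]
Its coefficients are polynomials in $c$, $\Delta$, $\beta_r$, $\Lambda_n$ and
$\Lambda_{2r}^{-1}$. The blocks for $\mathrm{P_V}$ and $\mathrm{P_{IV}}$ are
the matrix elements of this operator for $r=1$ and $r=2$. The following
comparison is the standard screening argument; see \cite{NN}, \cite{N26b}.

\begin{prop}\label{prop_Nagoya}
Let $r\in\{1,2\}$, $W=x^r/r$, $M=2$, $x_1=0$ and $x_2=1$. For $\lambda_0\ne0$, set
\[
\Lambda_{2r}=-\frac{\lambda_0^2}{4},\qquad
\Lambda_r=-\lambda_0\Bigl(a_1+a_2+\frac{r-1}{2}Q\Bigr),\qquad
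\beta_r=-\frac{\lambda_0a_2}{r},
\]
and $\Lambda_3=0$ if $r=2$. Then
$\langle\Delta_1|\Phi^{\Delta_2}(1/t)|\Lambda\rangle
=t^{-\kappa}\ee^{\beta_rt^r}Z(\lambda_0t^r;\nu)$.
For $r=2$, $\langle\Delta_1|$ is the vacuum.
\end{prop}
\begin{proof}
By polynomiality we may take $\nu_i=m_ib$ with $m_i\in\Z_{\ge0}$, and generic
$b$, $\alpha$ with $\Re b>0$. The Virasoro algebra acts on
$\mathcal F_a=\C[P_1,P_2,\ldots]$, where $P_0=a$, by
\[
\sum_nL_nx^{n-2}=-:\!\mathcal J(x)^2\!:-\,Q\mathcal J'(x),\qquad
\mathcal J(x)=\frac{\lambda_0x^{r-1}}2+\sum_{n\ge0}\frac{P_n}{x^{n+1}}
-\frac12\sum_{n\ge1}nx^{n-1}\frac{\partial}{\partial P_n}.
\]
The part of $L_{r-n}$ of highest degree is multiplication by $-\lambda_0P_n$.
Hence $\mathcal F_{a_1+a_2}\cong V^{[r]}_\Lambda$ and
$\mathcal F_{a_1}\cong V^{[r]}_{\Lambda'}$, with generator $1$. The free vertex
operator $\mathcal F_{a+\beta}\to\mathcal F_a$ of dimension $\beta(Q-\beta)$ is
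\[
V_\beta(x)f=x^{-2\beta a}\ee^{-\lambda_0\beta W(x)}
\exp\Bigl(2\beta\sum_{n\ge1}\frac{P_n}{nx^n}\Bigr)f(P_1+\beta x,P_2+\beta x^2,\ldots).
\]
Multiply $V_{\alpha_2}(t)$ by $m_2$ currents $V_b$, expand in the local
coordinate at $t$, and integrate term by term over Hankel contours. The
commutator of $L_n$ with $V_b$ is a total derivative, and the leading integral
is nonzero by Lemma \ref{lem_local} below. By uniqueness, the resulting
operator is a constant multiple of $t^{-2\Delta_2}\Phi^{\Delta_2}(1/t)$.

Next put $P_n=b\sum t_k^n$ ($n\geq1$), summed over $m_1$ particles attached to
$0$. Then \eqref{eq_loop} says that
$\langle L_nf\rangle=\delta_{n,0}\Delta_1\langle f\rangle$ for $n\le r-1$. So
the local expectation is the pairing with $\langle\Delta_1|$. After the rescaling
$x\mapsto tx$, the matrix element is the term by term integral of
\eqref{eq_factor}.
\end{proof}

\subsection{Stokes automorphisms}

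Let $\mathcal A$ be the set of the numbers $\beta(s_j-s_i)$ with
$\beta=b^{\pm1}$ and $i\ne j$. Their arguments are the \emph{Stokes
directions}, and all other directions are \emph{regular}. A Stokes direction is
\emph{simple} if it comes from only one choice of the type $\beta$ and the pair
$(i,j)$.

\begin{thm}\label{thm_cont}
The Borel transform $\widehat Z(\xi;\nu)$ extends holomorphically to an infinite
sector around each regular direction. It is holomorphic in the parameters and
entire in $\nu$. Locally uniformly in $\xi$ and the parameters,
$|\widehat Z|\le C\exp(C|\nu|^\sigma)$ for some $\sigma<2$.
\end{thm}

For a regular direction $\theta$ and $R>0$, we can therefore put
\[
S_\theta^RZ(\lambda;\nu)=1+\int_0^{R\ee^{\ii\theta}}\ee^{-\lambda\xi}\widehat Z(\xi;\nu)\,d\xi .
\]

A \emph{saddle connection} from $x_i$ to $x_j$ is a path $\gamma(\tau)$,
$0\le\tau\le1$, joining these centers and meeting no other center, with
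$W(\gamma(\tau))=s_i+\tau(s_j-s_i)$. Fix a type $\beta$ and a branch along
$\gamma$ of the form
\begin{equation}\label{eq_oneform}
(t-x_i)^{2\beta^2}\prod_{l=1}^{M'}(t-x_l)^{-2\beta a_l}\,dt .
\end{equation}
At $\tau=0$ it is asymptotic to $A_0v^{-2\beta(a_i-\beta)}dv$ with
$v=\tau^{1/e_i}$. At $\tau=1$ it is asymptotic to $-A_1v^{-2\beta a_j}dv$ with
$v=(1-\tau)^{1/e_j}$. The ratio $h=A_1/A_0$ does not depend on the branch, and
it is the exponential of an affine function of $\nu$. Define $G^\pm_l$ by
\[
\begin{array}{lll}
e_l=1:&G_l^-=\dfrac{1}{\Gamma(-\beta\nu_l)\Gamma(1+\beta^2-2\beta\alpha_l-\beta\nu_l)},
&G_l^+=\dfrac{2\pi}{\Gamma(1+\beta^2+\beta\nu_l)\Gamma(2\beta\alpha_l+\beta\nu_l)},\\[4mm]
e_l=2:&G_l^-=\dfrac{2^{\beta^2-\beta\nu_l}}{\sqrt\pi\,\Gamma(-\beta\nu_l)},
&G_l^+=\dfrac{\sqrt\pi\,2^{\beta\nu_l}}{\Gamma(1+\beta^2+\beta\nu_l)}.
\end{array}
\]

\begin{dfn}\label{def_Y}
Put $\omega=\beta(s_j-s_i)$, $y=2\pi h\,G_i^-G_j^+$ and
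\[
\mu=\frac{2\beta a_j-1}{e_j}-\frac{2\beta(a_i-\beta)-1}{e_i}.
\]
With $\mathbf 1_l$ the unit vectors of $\C^M$ and the principal branch of the power, we define
\[
(Y_{\beta,\gamma}f)(\lambda;\nu)=y\,(\omega\lambda)^{\mu}\,\ee^{-\omega\lambda}\,
f(\lambda;\nu-\beta\mathbf 1_i+\beta\mathbf 1_j).
\]
\end{dfn}

For a simple Stokes direction $\theta=\arg\beta(s_j-s_i)$, set
\begin{equation}\label{eq_S}
\mathfrak S_\theta=\prod_\gamma E_\beta(Y_{\beta,\gamma}),
\end{equation}
where $E_\beta$ is the series \eqref{eq_E}. The product is over the saddle
connections from $x_i$ to $x_j$, in any order; there are at most two.

Any Stokes direction splits into simple ones under a generic small change of
the parameters, because $b$ and the $s_i$ can be varied independently. In
general we fix such a change, multiply the operators \eqref{eq_S} with the
directions decreasing from left to right, and continue the coefficients back to
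the given parameters. This defines $\mathfrak S_\theta$. Its coefficients are
holomorphic except for poles at rational values of $b^2$. Let
$\mathfrak S_\theta^R$ be the sum of its terms of total degree at most $R$ in
the operators $Y$.

\begin{thm}\label{thm_Stokes}
Let $\theta$ be a Stokes direction, and let $\theta_-<\theta<\theta_+$ be close
to it. For every $L>0$ and all sufficiently large $R$,
\begin{equation}\label{eq_main}
S^R_{\theta_+}Z=\mathfrak S^R_\theta\,S^R_{\theta_-}Z+O\bigl(\ee^{-L|\lambda|}\bigr)
\qquad(\lambda\to\infty,\ \arg\lambda=-\theta),
\end{equation}
locally uniformly in $\nu\in\C^M$. If $b^2$ is rational, the first term on the
right means the constant term of its Laurent expansion in $b$. The formula may
be differentiated with respect to $b$ and $\nu$.
\end{thm}

Thus $\mathfrak S_\theta$ is the Stokes automorphism of $Z$. For $b>0$ the two
types have the same directions, and the factors $E_bE_{1/b}$ combine into the
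series of Faddeev's quantum dilogarithm.

\begin{thm}\label{thm_res}
For all parameters and all $\nu$, the series $Z$ is resurgent. More precisely,
fix a point near $\xi=0$. For every $L>0$ there is a finite set $\Sigma_L$ of
sums of elements of $\mathcal A$ such that $\widehat Z$ continues analytically
along every path of length at most $L$ that starts at this point and avoids
$\Sigma_L$.
\end{thm}

We prove the three theorems in Section 4, after the preparations of the next
section.

\section{Screening integrals}

We call $\nu$ a \emph{lattice point} if $\nu_i=m_ib+n_ib^{-1}$ with
$m_i,n_i\in\Z_{\ge0}$. We then attach to $x_i$ exactly $m_i$ particles of type
$b$ and $n_i$ of type $b^{-1}$, and $N$ is the total number of particles. Since
$Z(\lambda;0)=1$, we take $N\ge1$ in all estimates. Put
\[
\eta=\min\bigl\{1,\ |\Im b^2|,\ \dist(2\alpha_i,b\Z+b^{-1}\Z)\ \ (i\le M,\ e_i=1)\bigr\}.
\]
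In this section we assume $\Re b>0$ and $\eta>0$. The constants $C$ and
$\varepsilon$ do not depend on $N$ or $\eta$, and they remain uniform as
$\Re b\to0$.

\subsection{Regularization}

Contours of different types have different directions of decay, so they may
cross. At a crossing $\Omega$ has a double pole, which we now remove.

Write $w_k=W(t_k)$ and measure distances in the flat metric $|dW|$. Put
$D=100(|b|+|b|^{-1})/|Q|$, so that $100\le D\le C/\eta$. Two particles of
different types form a \emph{pair} if their distance is at most $\delta$. Let
$\mathcal U_\delta$ be the set of configurations, with no particle at a singular
point, in which particles of the same type are more than $D\delta$ apart and
the members of each pair are more than $D\delta$ away from all centers. In such a
configuration a particle belongs to at most one pair.

\begin{lem}\label{lem_reg}
There is a smooth closed multivalued form $\Omega^\reg$ on $\mathcal U_\delta$
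that equals $\Omega$ where there is no pair, and that changes by an exact form
when $\delta$ is decreased. In the coordinates $w_k$, its coefficients are at
most $C^N$ times the maximum of the coefficient of $\Omega$ over the
configurations obtained by moving the members of each pair, by less than
$D\delta/10$, to mutual distance $2\delta$. The construction is linear and
applies also to $\Omega$ multiplied by a holomorphic function of the power sums.
\end{lem}
\begin{proof}
For a pair $(k,l)$ use the coordinates $\varrho=w_k-w_l$ and
$X=(b_kw_k+b_lw_l)/Q$. We have
$(t_k-t_l)^{-2}dt_kdt_l=(\varrho^{-2}+O(1))\,dw_kdw_l$. The other factors depend
on the pair only through expressions
$b_k\psi(w_k)+b_l\psi(w_l)=Q\psi(X)+O(\varrho^2)$ with $\psi$ holomorphic. Hence
there is no term of order $\varrho^{-1}$, and we can write uniquely
\[
\Omega=\sum_{B}\Omega_B\wedge\bigwedge_{\varrho\in B}\varrho^{-2}d\varrho .
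\]
Here $B$ runs over the subsets of the set of pairs, and $\Omega_B$ is a
holomorphic form of top degree in the coordinates not in $B$.

Take a smooth function $\chi$ that vanishes near $0$ and equals $1$ on
$[1/2,\infty)$. Replace each $\varrho^{-2}d\varrho$ by
$-d(\chi(|\varrho|/\delta)/\varrho)$. All the terms remain closed. The
replacements for different pairs commute, and each does nothing when
$|\varrho|\ge\delta/2$. Hence we obtain a form on all of $\mathcal U_\delta$.
Its derivative in $\delta$ is exact, because $\partial_\delta\chi/\varrho$ is
smooth and supported in $|\varrho|\le\delta/2$. The bound follows from Cauchy's
inequalities on the circles $|\varrho|=2\delta$ with $X$ fixed.
\end{proof}

Consequently, the integral of $\Omega^\reg$ over a product of contours, on whose
ends the exponential factors decay, does not depend on small $\delta$. It is
invariant under deformations in which contours of the same type stay apart.
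Contours of different types may pass through each other. Contours may also be
slid across a center with $e_i=2$, one type at a time.

\subsection{Contours and local integrals}

Let $\theta$ be regular. For each type $\beta$, the rays
$s_i+\ee^{\ii\theta}\beta^{-1}\R_{\ge0}$ are parallel and disjoint. For small
$d>0$, let $w_k$ run clockwise along the curve at distance $d_k=d(1+k/N)$ from
the ray of type $b_k$ issuing from $s_{i(k)}$. Lift this curve to a contour for
$t_k$ passing near $x_{i(k)}$. If $e_{i(k)}=2$, either lift may be used. With
$\delta=d/(2DN)$, the product of the contours lies in $\mathcal U_\delta$.

Let $I_\theta$ be the integral of $\Omega^\reg$ over this cycle, and let $J_i$ be
the corresponding integral in the local model at $x_i$. They converge for
$|\arg\lambda+\theta|<\pi/2$. We define the leading term and the normalized
integral by
\[
I^0=C_0\,\ee^{-\lambda\sum\nu_is_i}\prod_iJ_i,\qquad Z_\theta(\lambda;\nu)=I_\theta/I^0,
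\]
with branches related by \eqref{eq_factor}. The ratio does not depend on $d$,
the branch or the lifts. It is unchanged when $\theta$ moves through regular
directions.

Since $\Re b>0$, in the local model we can turn the rays of both types to the
direction $-\arg\lambda$. The contours then become disjoint and no
regularization is needed. In particular, the moments satisfy \eqref{eq_loop}.
The next lemma is a confluent form of the evaluation in \cite{DF}. We prove it
because we need the exact phases.

\begin{lem}\label{lem_local}
In the local model, let the ray of type $b$ be $\R_{\ge0}$. Let $J$ be the
integral with total screening charge $\nu$, and put $a=\alpha+\nu$ and
$\Lambda=b\lambda$. Add a particle $u_0$ of type $b$ on an outermost contour
$\mathcal C$, on which $\arg u_0$ goes from $2\pi/e$ to $0$, and multiply the
integrand by
\[
u_0^{-2ba}\,\ee^{-\Lambda u_0^e}\prod_{k\ge1}(1-u_k/u_0)^{-2bb_k},
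\]
where the product tends to $1$ as $u_0\to\ee^{\pi\ii/e}\infty$. The new integral
is $J^+=\rho_e(\nu)J$, where
\[
\rho_1(\nu)=\frac{2\pi\ii\,\ee^{-2\pi\ii ba}\,\Gamma(1+b^2)\,\Lambda^{2ba-1}}
{\Gamma(1+b^2+b\nu)\,\Gamma(2b\alpha+b\nu)},\qquad
\rho_2(\nu)=\frac{\sqrt\pi\,\ee^{-\pi\ii b\nu}\,2^{b\nu}\,\Gamma(1+b^2)\,\Lambda^{b\nu-1/2}}
{\Gamma(1+b^2+b\nu)}.
\]
The same holds with $b$ replaced by $b^{-1}$. In particular, $J_i\ne0$.
\end{lem}
\begin{proof}
We may take $\lambda>0$ and disjoint contours around $\R_{\ge0}$ in the
$w$-plane. Both sides are then holomorphic in $b$ for $\Re b>0$. So we may
assume $b>2$ and, by scaling, $\Lambda=1$. For $x\in\mathcal C$, insert
$P=(u_0-x)^{b^2}\prod_{k\ge1}(x-u_k)^{bb_k}$ in $J^+$ and restrict $u_0$ to the
part of $\mathcal C$ after $x$. Choose the branch for which the arguments of the
factors tend to $0$ at the final end of $\mathcal C$. Call the result $\psi(x)$.

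With $\jmath=\sum_{k\ge0}b_k/(x-u_k)$, we have $P'=b\jmath P$ and
$P''=(b^2\jmath^2+b\jmath')P$. Integrate by parts with the vector field
$\sum_{k\ge0}u_k^{2-e}(x-u_k)^{-1}\partial/\partial u_k$. There is no boundary
term, since $b^2>2$. Writing $n=b\nu+b^2$ and $m=2b\alpha-b^2$, we obtain
\[
x\psi''+(x+m)\psi'-n\psi=0\quad(e=1),\qquad
\psi''+2x\psi'-2n\psi=0\quad(e=2).
\]
Dominated convergence at the two ends of $\mathcal C$ gives
\begin{align*}
\psi&=\bigl(J+o(1)\bigr)\Gamma(1+b^2)\,(ex^{e-1})^{-1-b^2}x^{b\nu-2ba}\,\ee^{-x^e}
&&(\arg x\to0),\\
\psi&=\bigl(J^++o(1)\bigr)\ee^{-\pi\ii b^2}x^{n}&&(\arg x\to2\pi/e).
\end{align*}
The first line identifies $\psi$ as the recessive solution.

For $e=1$ it follows that $\psi=J\,\Gamma(1+b^2)\,\ee^{-x}U(m+n,m,x)$, where $U$ is
Tricomi's function. The expression of $U$ by Kummer's functions shows that
\[
|x|^{-n}\ee^{-x}U(m+n,m,x)\to\frac{2\pi\ii\,\ee^{-\pi\ii m}}{\Gamma(m+n)\Gamma(1+n)}
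\]
at the initial end of $\mathcal C$. For $e=2$ it follows that
\[
\psi=J\,\frac{2^{b\nu}\,\Gamma(1+b^2)}{\Gamma(1+n)}\int_0^\infty v^n\ee^{-(x+v)^2}dv,
\]
and the integral is asymptotic to $\sqrt\pi\,|x|^n$ at the initial end.
Comparison with the second line gives $\rho_e$. The Gamma functions have no poles
when $\eta>0$.
\end{proof}

\subsection{A uniform estimate}

\begin{prop}\label{prop_bound}
Let $\theta$ be regular and $0<\phi<\pi/2$. At every lattice point,
\begin{equation}\label{eq_bound}
|Z_\theta(\lambda;\nu)|\le(C/\eta)^{CN^2}\qquad(|\lambda|\ge CN,\ |\arg\lambda+\theta|\le\phi).
\end{equation}
Moreover, $Z_\theta$ is the Borel sum of $Z$ in the direction $\theta$. In a
sector around $\theta$ that does not depend on $\nu$ or $\eta$, we have
\begin{equation}\label{eq_boundB}
|\widehat Z(\xi;\nu)|\le(C/\eta)^{CN^2}\ee^{CN|\xi|}.
\end{equation}
\end{prop}
\begin{proof}
Take $d=N/|\lambda|$ and put $z_k=2+|w_k-s_{i(k)}|/d$. By Lemma \ref{lem_reg}, it
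suffices to estimate $\Omega$ at configurations in which each particle is within
$d/(20N)$ of its contour and all flat distances $\ell_{kl}$ between particles
are at least $\delta$.

{\bf Step 1.} We estimate the mutual distances. Put $\sigma_{kl}=d^{1/e_i}$ if
$i(k)=i(l)=i$, and $\sigma_{kl}=1$ otherwise. We claim that
\begin{equation}\label{eq_dist}
\varepsilon(z_kz_l)^{-C}\min(1,\ell_{kl}/d)\le|t_k-t_l|/\sigma_{kl}\le Cz_kz_l .
\end{equation}
The upper bound follows from $|t_k-x_{i(k)}|\le Cd^{1/e_{i(k)}}z_k$. For the lower
bound we may assume that $|t_k-t_l|$ is at most half of the distance from $t_k$
to the poles, which is at least $\varepsilon/z_k$. Then
$\ell_{kl}\le|t_k-t_l|\max|W'|$, where the maximum is over the segment. This
maximum is at most $C(z_kz_l)^C$, and at most $Cd^{1-1/e_i}(z_kz_l)^C$ if both
particles are attached to $x_i$. This settles the case of a common center. For
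different centers it suffices to note that either $\ell_{kl}\ge\varepsilon$ or
$z_kz_l\ge\varepsilon/d$, because the $s_i$ are distinct.

Fix $k$ and one of the $2M$ rays, and let $d'$ be the distance from $w_k$ to this
ray. For the particles $l$ around this ray,
$\ell_{kl}\ge|d_l-d'|-d/(20N)$, and the $d_l$ are spaced by at least $d/N$. Use
$\ell_{kl}\ge\delta$ for the three nearest ones, and
$\sum_{n=1}^N\log(N/n)\le N$ for the others. This gives
$\sum_l\log^+(d/\ell_{kl})\le CN+C\log(1/\eta)$. Hence
\begin{equation}\label{eq_energy}
\sum_{k<l}\Bigl|\log\frac{|t_k-t_l|}{\sigma_{kl}}\Bigr|
\le CN^2\log\frac C\eta+CN\sum_k\log z_k .
\end{equation}

{\bf Step 2.} We estimate the integrand. The contours are semialgebraic curves
of bounded degree, so $\arg(t-t')$ has bounded oscillation along each of them,
uniformly in $t'$. Thus we can choose the branch so that the arguments of all
factors with non-integer exponents are bounded. Then $\log|C_0|=O(N^2)$.

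Let $i=i(k)$. Up to factors between $\varepsilon z_k^{-C}$ and $Cz_k^C$, the
quantity $|t_k-x_j|$ equals $d^{1/e_i}$ for $j=i$ and $1$ for $j\ne i$. Also
$|dt_k/dw_k|\le Cd^{1/e_i-1}$ and
$\Re\bigl(\lambda b_k(w_k-s_i)\bigr)\ge\varepsilon Nz_k-CN$. The total power of $d$
coming from the center $x_i$ is $\kappa_i=\nu_i(Q-2\alpha_i-\nu_i)/e_i$. Together
with \eqref{eq_energy}, this yields
\begin{equation}\label{eq_pointwise}
|\Omega^\reg|\le(C/\eta)^{CN^2}\Bigl|\ee^{-\lambda\sum\nu_is_i}\,d^{\sum\kappa_i}\Bigr|
\prod_kz_k^{CN}\ee^{-\varepsilon Nz_k}\frac{|dw_k|}{d}.
\end{equation}
The integral of the last product is at most $\ee^{CN^2}$.

{\bf Step 3.} We bound $I^0$ from below. For $|z|\le CN$, Stirling's formula and
the recurrence of $\Gamma$ give
$|\Gamma(z)|\le C^NN^{\Re z}/\min(1,\dist(z,\Z))$. Hence each factor in Lemma
\ref{lem_local} satisfies $|\rho_e|\ge(\eta/C)^{CN}|d^{(1-2ba)/e}|$, and
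similarly for the other type. The exponent $(1-2ba)/e$ is the increment of
$\kappa_i$ under $\nu_i\mapsto\nu_i+b$. Rearranging the contours changes $J_i$
only by a choice of branch, that is, by a factor $\ee^{O(N^2)}$. Therefore
$|J_i|\ge(\eta/C)^{CN^2}|d^{\kappa_i}|$, and \eqref{eq_bound} follows.

{\bf Step 4.} We identify the asymptotic expansion. In this paragraph the
constants may depend on $\nu$ and $\eta$. Put $\varpi=\max_k|w_k-s_{i(k)}|$, and
replace $\ee^H$ in \eqref{eq_factor} by its part of weight less than $n$. The
regularized form changes by at most $C^{n+1}\varpi^n$ times the right side of
\eqref{eq_pointwise}. For small $\varpi$ this is Taylor's formula. Elsewhere it
holds for the two forms separately, since \eqref{eq_pointwise} is valid also for
the local models. We have $\varpi\le d\max z_k$, and the local moments satisfy
\eqref{eq_loop}. Integration therefore gives
\[
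\Bigl|Z_\theta-\sum_{k<n}Z_k\lambda^{-k}\Bigr|\le C^{n+1}n!\,|\lambda|^{-n}.
\]

By varying $\theta$ and taking $\phi$ close to $\pi/2$, we obtain this estimate
and \eqref{eq_bound} in a fixed sector of opening greater than $\pi$. By Watson's
theorem, $Z_\theta$ is the Borel sum of $Z$, and
$\widehat Z=\frac1{2\pi\ii}\int\ee^{\lambda\xi}Z_\theta\,d\lambda$. The integral
is over the boundary of the part $|\lambda|\ge CN$ of this sector. So
\eqref{eq_bound} gives \eqref{eq_boundB} for $|\xi|\ge\rho_0$. For
$|\xi|\le\rho_0$ we use Lemma \ref{lem_Gevrey}.
\end{proof}

\subsection{The jump at lattice points}

\begin{prop}\label{prop_jump}
If $\theta$ is a simple Stokes direction, then
$Z_{\theta_+}=\mathfrak S_\theta Z_{\theta_-}$ at all lattice points.
\end{prop}

The right side is a finite sum of values at lattice points, because $G_i^-$
vanishes when no particle of type $\beta$ is attached to $x_i$.

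\begin{proof}
By \eqref{eq_sym} we may assume $\theta=\arg\omega$ with $\omega=b(s_j-s_i)$. Put
$\Lambda=\omega\lambda$, $q=\ee^{2\pi\ii b^2}$ and $[k]=(1-q^k)/(1-q)$.

{\bf Step 1.} We turn the contours from $\theta_+$ to $\theta_-$. The only
obstruction is that the contours of type $b$ attached to $x_i$ run into $x_j$
and its contours of type $b$. This happens exactly along the saddle connections.
If there are two, then $e_i=e_j=2$, and they leave $x_i$ and reach $x_j$ on
opposite sides. They can then be treated one after the other. So consider one
connection $\gamma$.

Rescale the local coordinates so that $W-s_l=(s_j-s_i)u^{e_l}$ for $l=i,j$, and so
that $\gamma$ leaves $x_i$ along $\arg u=0$ and reaches $x_j$ along
$\arg u=\pi/e_j$. After sliding if necessary, the contours of type $b$ run from
$\arg u=2\pi/e_l$ to $\arg u=0$ near both centers. Number the $m=m_i$ contours
at $x_i$ from the inside. Each has an outgoing strand along $\gamma$, and if
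$e_i=1$ also an incoming strand. Looking along $\gamma$, we see from right to left
the incoming strands $m,\ldots,1$ and then the outgoing strands $1,\ldots,m$.

These strands pass to the left of $x_j$ for $\theta_+$, and to the right for
$\theta_-$. Move them one at a time in the above order. A strand on the left,
oriented away from $x_i$, is homologous to the strand on the right plus a new
contour attached to $x_j$ that lies outside those already present. Hence
$Z_{\theta_+}(\nu)$ is a sum over sets of strands, containing at most one strand
of each particle. A set of $k$ strands contributes
$Z_{\theta_-}(\nu-kb\mathbf 1_i+kb\mathbf 1_j)$ times a ratio of leading terms
$I^0$. This ratio is a product of one factor for each transferred particle.

{\bf Step 2.} We compute this factor. First suppose that the outermost particle
is transferred along its outgoing strand. To leading order it moves in the field
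\eqref{eq_oneform}. At $x_j$ we have $u=\ee^{\pi\ii/e_j}v$. By Lemma
\ref{lem_local}, the factor is
\[
T=-h\,\ee^{-\Lambda}\,\ee^{-\pi\ii(1-2ba_j)/e_j}\,
\frac{\rho_{e_j}(\nu_j)}{\rho_{e_i}(\nu_i-b)},
\]
where $\nu$ denotes the charges just before the transfer.

Next suppose that $m'$ particles of type $b$ are present at $x_i$, and that $n$
of them lie inside the transferred one. Compare the branches, starting from the
configuration in which all these particles lie on $\arg u=\pi/e_i$. For each of
the $m'-1-n$ outer particles, the argument of the difference is larger by $\pi$
than in the first case. This gives the factor $q^{1-m'}T\cdot q^n$ for an outgoing
strand. For an incoming strand, the arguments of the differences with the center
and with the $n$ inner particles are also larger by $2\pi$, and the orientation
is reversed. This gives $q^{1-m'}T\cdot(-\zeta q^{-n})$, where
$\zeta=\ee^{-4\pi\ii b\alpha_i}$. We put $\zeta=0$ if $e_i=2$. Particles of the
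other type produce no phases.

{\bf Step 3.} We sum over the sets with $l$ incoming and $k-l$ outgoing strands.
The factors $q^{1-m'}T$ are common to all sets of size $k$. By the $q$-binomial
theorem, the remaining factors add up to
\[
\sum_{l=0}^k(-\zeta)^lq^{-l(l-1)/2}\binom ml_{q^{-1}}\binom{m-l}{k-l}_q
=\binom mk_q\prod_{l=0}^{k-1}(1-\zeta q^{1-m+l}).
\]
Therefore the sum over all sets is $\sum_kX^kZ_{\theta_-}/[k]!$, where $X$ is the
shift $\nu\mapsto\nu-b\mathbf 1_i+b\mathbf 1_j$ with coefficient $fT$, and
\[
f=q^{1-m}[m](1-\zeta q^{1-m})
=\frac{1-\ee^{-2\pi\ii b\nu_i}}{1-q^{-1}}\bigl(1-\zeta\ee^{-2\pi\ii b(\nu_i-b)}\bigr).
\]
In the last equality we used $b\nu_i\in mb^2+\Z$. Lemma \ref{lem_local} and the
reflection formula give, for both values of $e_i$ and $e_j$,
\begin{align*}
f/\rho_{e_i}(\nu_i-b)&=\Gamma(-b^2)\,G_i^-\,\Lambda^{(1-2b(a_i-b))/e_i},\\
-\ee^{-\pi\ii(1-2ba_j)/e_j}\rho_{e_j}(\nu_j)&=\ii\,\Gamma(1+b^2)\,G_j^+\,\Lambda^{(2ba_j-1)/e_j}.
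\end{align*}
Since $\Gamma(-b^2)\Gamma(1+b^2)=-\pi/\sin\pi b^2$, we get
$X=Y_{b,\gamma}/(2\ii\sin\pi b^2)$. Finally, Euler's identity
\[
\sum_{k\geq0}\frac{X^k}{[k]!}=\exp\sum_{k\geq1}\frac{(1-q)^kX^k}{k(1-q^k)}
\]
turns the sum into $E_b(Y_{b,\gamma})$.
\end{proof}

\section{General momenta}

\subsection{Interpolation}

For $K\ge1$, put $\mathcal N_K=\{mb+nb^{-1}\mid 0\le m,n<K\}^M$. For an entire
function $f$ on $\C^M$, let $\Pi_Kf$ be its remainder on division by the
polynomials $\prod_{0\le m,n<K}(\nu_i-mb-nb^{-1})$, $i=1,\ldots,M$. It has degree
less than $K^2$ in each variable and depends holomorphically on $b\in\C^\times$.
For $b^2\notin\R$ it is the Lagrange interpolation polynomial on $\mathcal N_K$.

\begin{lem}\label{lem_interp}
Let $\eta>0$ and $|\nu|\le K$.
\begin{enumerate}
\item We have $|\Pi_Kf(\nu)|\le(C/\eta)^{CK^2}\max_{\mathcal N_K}|f|$.
\item If $|f|\le A\exp(B|\nu|^\sigma)$ on $\C^M$ with $0<\sigma<2$, then
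$|f(\nu)-\Pi_Kf(\nu)|\le A(C/\eta)^{CK^2}K^{-\varepsilon K^2}$. Here $C$ and
$\varepsilon$ depend on $B$ and $\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $|mb+nb^{-1}|\ge\varepsilon\eta\max(|m|,|n|)$, and
\[
\sum_{0<\max(|m|,|n|)<K}\log\frac{K}{\max(|m|,|n|)}=\sum_{0<l<K}8l\log\frac Kl\le CK^2 .
\]
So each Lagrange basis polynomial in one variable is at most $(C/\eta)^{K^2}$ on
$|\nu_i|\le K$. This proves (1).

For (2), note that $\Pi_K$ reproduces the Taylor polynomial of $f$ of total
degree less than $K^2$. By Cauchy's inequality on $|\nu|=K^{2/\sigma}$, for large
$K$ the rest of the Taylor series is at most
$2A\ee^{BK^2}(CK^{1-2/\sigma})^{K^2}$ on $|\nu|\le CK$. Apply (1) to this rest.
\end{proof}

\subsection{Proof of Theorem \ref{thm_cont}}

Fix a regular direction $\theta$ and a small polydisc $\mathcal P$ around the
given parameters. For small $\phi>0$ and any $R>0$, let
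\[
\mathcal D=\{|\xi|<\rho_0\}\cup\{|\xi|<R,\ |\arg\xi-\theta|<\phi\}.
\]
Put $F_K=\Pi_{K+1}\widehat Z-\Pi_K\widehat Z$. By Lemma \ref{lem_Gevrey}, it is
holomorphic for $|\xi|<\rho_0$, all $\nu$, and all parameters in $\mathcal P$.

{\bf Step 1.} Suppose that $\eta>0$ and $\Re b\ne0$, which holds almost everywhere
in $\mathcal P$. On $\mathcal N_{K+1}$ we have $N\le2MK$. By \eqref{eq_boundB},
\eqref{eq_sym} and Lemma \ref{lem_interp}(1), $F_K$ extends to $\mathcal D$ and is
bounded there by $(C/\eta)^{CK^2}$ for $|\nu|\le K$. On $|\xi|<\rho_0$, Lemmas
\ref{lem_Gevrey} and \ref{lem_interp}(2) improve this bound by the factor
$K^{-\varepsilon K^2}$, and they show that
\begin{equation}\label{eq_series}
\widehat Z=\Pi_1\widehat Z+\sum_{K\ge1}F_K .
\end{equation}
By the two-constants theorem, on each compact subset of $\mathcal D$ we have
\begin{equation}\label{eq_FK}
|F_K|\le(C/\eta)^{CK^2}K^{-\varepsilon K^2}\qquad(|\nu|\le K),
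\end{equation}
where $\varepsilon$ depends on the subset.

{\bf Step 2.} We remove $\eta$. Map $\mathcal D$ conformally onto the unit disc,
fixing $0$, and let $F_{K,n}$ be the Taylor coefficients of $F_K$ in the new
variable. They are holomorphic on all of $\mathcal P$. For each $\varrho<1$,
\eqref{eq_FK} gives
\[
\log|\varrho^nF_{K,n}|\le CK^2\log(C/\eta)-\varepsilon K^2\log K
\]
almost everywhere in $\mathcal P$. The function $\log\eta$ is locally integrable.
Indeed, $\log|\Im b^2|$ is. Moreover, the lattice $b\Z+b^{-1}\Z$ has
$O(|\Im b^2|^{-2})$ points in a bounded set, so the integral of $|\log\eta|$ over
the charges is $O(1+|\log|\Im b^2||)$. The sub-mean value inequality for the
plurisubharmonic function $\log|F_{K,n}|$ now gives the same bound without
$\eta$ at every point of a smaller polydisc. There $F_K$ extends to
$\mathcal D$, jointly holomorphically, and \eqref{eq_FK} holds without $\eta$.

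{\bf Step 3.} Since $F_K$ has degree at most $CK^2$ in $\nu$, we get
\[
|F_K|\le CK^{-\varepsilon K^2}\max(1,|\nu|/K)^{CK^2}\qquad(\nu\in\C^M).
\]
So \eqref{eq_series} converges locally uniformly and provides the continuation.
Choose $\varepsilon'>0$ with $C\varepsilon'<\varepsilon/2$. The terms with
$K^{1+\varepsilon'}\ge|\nu|$ have a bounded sum. The sum of the others is at most
$C\exp\bigl(C|\nu|^{2/(1+\varepsilon')}\log(2+|\nu|)\bigr)$. This proves the
bound in $\nu$. As $R$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm_Stokes}}

Let $\mathcal P$ be a polydisc around the given parameters on whose closure
$\theta_\pm$ remain regular. Near the perturbed parameters used to define
$\mathfrak S_\theta$, choose a small closed polydisc
$\mathcal P'\subset\mathcal P$ on which $\eta>0$, $\Re b\ne0$, and the Stokes
directions between $\theta_-$ and $\theta_+$ are simple. The operators $Y$ are
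invariant under the second substitution in \eqref{eq_sym}, so we may assume
$\Re b>0$ on $\mathcal P'$. For $\arg\lambda=-\theta$, put
\[
F(\lambda;\nu)=S^R_{\theta_+}Z-\mathfrak S_\theta^RS^R_{\theta_-}Z,\qquad
K=\lfloor|\lambda|^{1/2}\rfloor .
\]
Below, $|\lambda|$ is large in terms of $R$, while $C$ and $\varepsilon$ do not
depend on $R$.

{\bf Step 1.} Let the parameters lie in $\mathcal P'$ and let
$\nu\in\mathcal N_K$, so that $N^2\le C|\lambda|$. Proposition \ref{prop_jump},
applied to each of the simple directions, gives
$Z_{\theta_+}=\mathfrak S_\theta Z_{\theta_-}$. The shifts preserve $N$, and only
powers $Y^k$ with $k\le N$ contribute. Their coefficients in $E_\beta$ are at most
$\ee^{CN^2}$. The coefficient of each $Y$ is at most
$|\lambda|^{CN}|\ee^{-\omega\lambda}|\le\ee^{-\varepsilon|\lambda|}$.

By \eqref{eq_bound}, the terms of total degree greater than $R$ therefore add up
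to at most $\ee^{(C-\varepsilon R)|\lambda|}$. By \eqref{eq_boundB}, the
differences $Z_{\theta_\pm}-S^R_{\theta_\pm}Z$ obey the same bound. Hence
\begin{equation}\label{eq_Fsmall}
|F(\lambda;\nu)|\le\ee^{(C-\varepsilon R)|\lambda|}.
\end{equation}

{\bf Step 2.} We extend \eqref{eq_Fsmall} to all $\nu$. By Theorem \ref{thm_cont}
and Definition \ref{def_Y}, $F$ is entire in $\nu$, and
\[
\log|F|\le B\bigl(1+|\nu|^\sigma+(1+|\nu|)\log|\lambda|\bigr)\le|\lambda|+2B|\nu|^\sigma,
\]
where $B$ and $\sigma\in[3/2,2)$ depend on $R$. Here we used
$|\nu|\log|\lambda|\le|\nu|^{3/2}+(\log|\lambda|)^3$. Let $\nu$ lie in a compact
set. By Lemma \ref{lem_interp}(2), $F-\Pi_KF$ decays faster than any exponential
in $|\lambda|$. By Lemma \ref{lem_interp}(1) and Step 1, $\Pi_KF$ satisfies
\eqref{eq_Fsmall}. Hence so does $F$.

{\bf Step 3.} We extend the bound to $\mathcal P$. Put
$\Theta=\prod_{1\le k\le R}\sin(\pi kb^2)\sin(\pi kb^{-2})$. The function $\Theta F$
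is holomorphic on $\mathcal P$ and bounded there by a power of $|\lambda|$. On
$\mathcal P'$ it satisfies \eqref{eq_Fsmall}. By the two-constants theorem, on
each compact subset of $\mathcal P$ it is $O(\ee^{(C-\varepsilon R)|\lambda|})$,
with new constants that are still independent of $R$. For large $R$ this proves
\eqref{eq_main} when $b^2$ is not rational. Cauchy's formula on small circles in
$b$ and $\nu$ gives the remaining assertions. \qed

\subsection{Proof of Theorem \ref{thm_res}}

If $\mathcal A$ is empty, then $\widehat Z$ is entire by Theorem \ref{thm_cont}.
Otherwise, fix the parameters and let $\mathcal G$ be the linear span of the
series $\lambda^\mu(\log\lambda)^n\partial Z(\lambda;\nu)$. Here $\mu\in\C$,
$n\geq0$ and $\nu$ are arbitrary, and $\partial$ is a derivative of any order in
$b$ and $\nu$. The operators $S^R_\theta$ extend to $\mathcal G$ term by term. By
Theorem \ref{thm_Stokes}, for $g\in\mathcal G$, any $L'$ and large $R$,
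\begin{equation}\label{eq_bridge}
S^R_{\theta_+}g=S^R_{\theta_-}g+\sum_{0<|\omega|\le2L'}\ee^{-\omega\lambda}S^R_{\theta_-}g_\omega
+O(\ee^{-L'|\lambda|}),\qquad g_\omega\in\mathcal G,
\end{equation}
where $\omega$ runs over the sums of elements of $\mathcal A$ of direction
$\theta$. This relation is unitriangular, so it can be inverted in the same form.

{\bf Step 1.} For regular $\theta$, put
\[
M_\theta g(\xi)=\int_{\ee^{-\ii\theta}}^{\ee^{-\ii\theta}\infty}\ee^{\lambda\xi}S_\theta^Rg\,d\lambda .
\]
Since $S^R_\theta g$ has polynomial growth for $|\arg\lambda+\theta|\le\pi/2$, we
can rotate the path, and $M_\theta g$ is holomorphic off the cut
$\ee^{\ii\theta}\R_{\ge0}$. With $\lambda_1=\ee^{-\ii\theta}$ we have
\[
M_\theta Z(\xi)=-\frac{\ee^{\lambda_1\xi}}{\xi}
+\int_0^{R\ee^{\ii\theta}}\frac{\ee^{\lambda_1(\xi-\xi')}\widehat Z(\xi')}{\xi'-\xi}\,d\xi' .
\]
Its variation along a small loop around $0$ is $\pm2\pi\ii\widehat Z$. So it
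suffices to continue $M_\theta Z$.

We work modulo functions holomorphic in a fixed disc that contains all the paths
in question. A \emph{term} is a function $M_\theta g(\xi-\omega)$; it has
\emph{vertex} $\omega$ and cut $\omega+\ee^{\ii\theta}\R_{\ge0}$. If $R$ is large,
a term is unchanged when we increase $R$ or turn the cut through regular
directions. By \eqref{eq_bridge}, turning the cut across a Stokes direction
creates finitely many new terms. Their vertices lie on the Stokes ray issuing
from $\omega$, in a finite set that depends only on $\omega$ and the disc. Their
cuts are parallel to the turned cut. All this preserves the germ at a point
$\xi$, provided that the cut does not sweep over $\xi$.

{\bf Step 2.} Say that a cut \emph{points away} from $\xi$ if its direction makes
an acute angle with $\omega-\xi$. Suppose that a germ at $\xi$ is a finite sum of
terms. Turn each cut toward the direction of $\omega-\xi$ until it points away,
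and do the same with the new terms. If a vertex $\omega'$ is created at the Stokes
direction $\theta'$, then $\arg(\omega'-\xi)$ lies between $\arg(\omega-\xi)$ and
$\theta'$. So the new cut is turned further in the same sense, within the same
angle of size less than $\pi$. Hence the process stops after at most
$|\mathcal A|$ generations.

{\bf Step 3.} Let $\ell=\min\{|\omega|:\omega\in\mathcal A\}$, and move $\xi$ along a
piece of the path of length at most $\ell/4$. A term whose vertex is farther than
$\ell/4$ from the starting point is holomorphic along this piece, because its cut
points away. For any other term, keep turning the cut so that it points away from
$\xi$. This takes finitely many turns if the path avoids the vertex. The cuts
created in this way start at distance at least $\ell$ from that vertex and are
directed outward, whereas $\xi$ stays within $\ell/2$ of it. So only one
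generation of new terms appears.

We alternate Steps 2 and 3 at most $4L/\ell+1$ times. The total number of
generations is bounded in terms of $L$. Therefore all vertices that can occur lie
in a finite set $\Sigma_L$, independent of the path, and the continuation exists
along every path that avoids it. \qed

\section{The Painlev\'e blocks}

The blocks with two centers correspond to Painlev\'e equations. The cases $W=x$
and $W=x^2/2$ are those of $\mathrm{P_V}$ and $\mathrm{P_{IV}}$ by Proposition
\ref{prop_Nagoya}. The cases $W=x^3/3-x$ and $W=x+1/x$ have the singularity types
of $\mathrm{P_{II}}$ and $\mathrm{P_{III}}$.

\begin{cor}\label{cor_large}
Let $M=2$ and $c\ne1,25$. There is
$\varrho>\min\{|\omega|:\omega\in\mathcal A\}$ such that, as $k\to\infty$,
\[
Z_k(\nu)=-\sum_{\beta,\gamma}\frac{y}{4\pi\sin\pi\beta^2}\,
\frac{\Gamma(k+\mu)}{\omega^k}\bigl(1+O(k^{-1})\bigr)+O(k!\,\varrho^{-k}).
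\]
The sum is over the types with $|\beta|\le1$ and over all saddle connections, and
$y$, $\mu$, $\omega$ are as in Definition \ref{def_Y}.
\end{cor}
\begin{proof}
The rays $\arg\lambda=-\theta$, for the Stokes directions $\theta$, divide the
plane into sectors. After adding finitely many rays, each sector carries a
function $S^R_{\theta'}Z$ with asymptotic expansion $Z$. For large $R$ the jumps
across the added rays are $O(\ee^{-L|\lambda|})$. By Cauchy's theorem, $Z_k$ is
the sum over the rays of $\frac1{2\pi\ii}\int\lambda^{k-1}(\text{jump})\,d\lambda$,
taken over $|\lambda|\geq 1$, up to a bounded error.

Since $b^4\ne1$, the number $\beta^2$ is not an integer when $|\beta|\le1$. By
Theorem \ref{thm_Stokes}, the largest terms of the jumps are
\[
\frac{y}{2\ii\sin\pi\beta^2}\,(\omega\lambda)^\mu\ee^{-\omega\lambda}\bigl(1+O(\lambda^{-1})\bigr),
\]
and all other terms are exponentially smaller. Integration gives the formula.
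\end{proof}

\subsection{The $\mathrm{P_V}$ block}

Here $\omega=\pm\beta$ and $h=1$. For $|b|<1$ the two leading terms of $Z_k$ are
\begin{equation}\label{eq_PV}
-\frac{\pi}{\sin\pi b^2}\cdot
\frac{b^{-k}\,\Gamma\bigl(k+2b(a_2-a_1+b)\bigr)}
{\Gamma(-b\nu_1)\Gamma(1+b^2-2b\alpha_1-b\nu_1)\Gamma(1+b^2+b\nu_2)\Gamma(2b\alpha_2+b\nu_2)}
\end{equation}
and $(-1)^k$ times the same expression with the indices $1$ and $2$ exchanged.

\subsection{The $\mathrm{P_{IV}}$ block}

For the connection from $0$ to $1$ we have $\omega=\beta/2$ and
\[
\mu=2\beta a_2-\beta\nu_1+\beta^2-\tfrac12,\qquad
y=\frac{(2\pi)^{3/2}\,2^\mu}{\Gamma(-\beta\nu_1)\Gamma(1+\beta^2+\beta\nu_2)\Gamma(2\beta\alpha_2+\beta\nu_2)}.
\]
For the connection from $1$ to $0$ we have $\omega=-\beta/2$ and
\[
\mu=\beta\nu_1-2\beta a_2+2\beta^2+\tfrac12,\qquad
y=\frac{(2\pi)^{3/2}\,2^\mu}{\Gamma(1+\beta^2+\beta\nu_1)\Gamma(-\beta\nu_2)\Gamma(1+\beta^2-2\beta\alpha_2-\beta\nu_2)}.
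\]

For both blocks the numbers $\omega$ in Corollary \ref{cor_large} are distinct, so
the leading terms cannot cancel. Hence, for $c\ne1,25$, these blocks diverge as
soon as one of the coefficients $y$ is nonzero. This holds for generic momenta, as
was expected in \cite{N15}.

\begin{re}
Two special cases illustrate the constants. For $\alpha_2=-b/2$ and $\nu_2=0$, the
$\mathrm{P_V}$ block is the formal solution
${}_2F_0\bigl(-b\nu_1,1+b^2-2b\alpha_1-b\nu_1;1/(b\lambda)\bigr)$ of Kummer's
equation, and \eqref{eq_PV} agrees with Stirling's formula for its coefficients.
For $b^2=2$, the duplication formula gives $Y_{b,\gamma}=Y_{1/b,\gamma}^2$ for this
block. This is the identity that cancels the poles of the two terms of order
$\ee^{-b\lambda}$ in $E_b(Y_{b,\gamma})E_{1/b}(Y_{1/b,\gamma})$.
\end{re}

\end{document}
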